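\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,hyperref}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\F{\mathbb{F}}
\def\LL{\mathbb{L}}
\def\OO{\mathcal{O}}
\def\Fp{\overline{\mathbb{F}}_p}
\def\Ql{\overline{\mathbb{Q}}_{\ell}}
\def\End{\mathrm{End}}
\def\Gal{\mathrm{Gal}}
\def\Sw{\mathrm{Sw}}
\def\Fr{\mathrm{Fr}}
\def\ad{\mathrm{ad}}

\begin{document}

\title{Arakelov inequality and trace fields\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an abelian variety of $GL_2$ type over a global function field is isogenous to one satisfying the same Arakelov inequality as in characteristic zero. We deduce a finiteness statement expected by Lam: over all finite fields together, only finitely many number fields of given degree are trace fields of rank two local systems with infinite local monodromy on curves of given type. We also lift these local systems to characteristic zero for large $p$ and discuss the projective line with four singular points. Finally, we show that for general abelian varieties no bound independent of $p$ exists.
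\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Informal explanation of the problem}

Let $U$ be a smooth curve over a finite field $\F_q$ of characteristic $p$, and let $\LL$ be an irreducible $\ell$-adic local system of rank two on $U$ with determinant $\Ql(-1)$. The traces of Frobenius elements on $\LL$ generate a number field $E(\LL)$, called the {\it trace field}. It is the field of Hecke eigenvalues of the corresponding cusp form. We want to know which fields appear when the curve and the finite field vary.

{\bf Example 1.1.1.} Let $U=\P^1\setminus\{0,1,t,\infty\}$ and require non-trivial unipotent monodromy at all four points. There are about $q$ such local systems. Kontsevich \cite{Ko} computed them and observed that they usually form four Galois orbits, so that the trace fields have degree close to $q/4$. This is a function field analogue of Maeda's conjecture.

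It is natural to expect at least that trace fields of small degree are rare. Over $\C$ the similar statement follows from the Arakelov inequality \cite{Fa,De2}. For a semistable family $A$ of abelian varieties over a curve of genus $g$ with $n$ punctures, the degree $h(A)$ of the Hodge bundle satisfies
\begin{equation}\label{ar}
h(A)\leq \frac{\dim A}{2}\,\max(0,\,2g-2+n).
\end{equation}
Hence all such families of given dimension are parameterized by a scheme of finite type.

In characteristic $p$ the inequality (\ref{ar}) is false, because the Frobenius pullback multiplies $h(A)$ by $p$. This operation is an isogeny and does not change the local system, so one should ask whether (\ref{ar}) holds for {\it some} member of the isogeny class. For elliptic curves it is enough to undo Frobenius until the Kodaira--Spencer map becomes non-zero \cite{Sz}.

If a larger number field acts on $A$, then the Dieudonn\'e crystal splits into components of rank two which are permuted by Frobenius. Controlling one component and passing to the next by a partial Hasse invariant costs a factor $p$ at each step. We make all components semistable at the same time instead. The main point is that this can be done without leaving the class of Dieudonn\'e crystals.

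\subsection{Formal setup and results}

A {\it curve of type $(g,n)$} is $U=X\setminus S$, where $X$ is a smooth projective geometrically connected curve of genus $g$ and $S$ is an \'etale divisor of degree $n$. We write $\Sw$ for the sum of the Swan conductors over the geometric points of $S$, so $\Sw=0$ means tame ramification. For a semistable abelian variety $A$ over the function field of $X$, let $\omega_A$ be the bundle of invariant differentials of the N\'eron model. The {\it height} $h(A)=\deg\omega_A$ is a non-negative integer \cite{MB}.

{\bf Definition 1.2.1.} An abelian variety $A$ in characteristic $p$ is {\it of $GL_2$ type} if we are given a number field $F\subset\End(A)\otimes\Q$ of degree $\dim A$ such that, for each prime $v|p$ of $F$, the $p$-divisible group $A[v^\infty]$ has dimension $[F_v:\Q_p]$.

The height of $A[v^\infty]$ is always $2[F_v:\Q_p]$, so the last condition holds if $A$ has an $F$-linear polarization. It also holds if $A$ has potentially totally degenerate reduction at some place, because the rational character group of the torus is then a line over $F$. We do not assume that $A$ is ordinary, and we make no assumption on $p$ or on its decomposition in $F$.

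We prove the following.

{\bf 1.} Every semistable abelian variety of $GL_2$ type over a global function field is isogenous to one satisfying (\ref{ar}). The constant is optimal (Theorem 2.1.1).

{\bf 2.} Fix $g,n,d,c$. Consider all local systems $\LL$ as above with $\Sw(\LL)\leq c$ and with infinite monodromy at one puncture at least, on all curves of type $(g,n)$ over all finite fields. Only finitely many fields of degree at most $d$ are among their trace fields (Theorem 4.1.1).

{\bf 3.} For large $p$ these local systems come from characteristic zero (Theorem 4.2.1). In Example 1.1.1 the smallest degree of a trace field different from $\Q$ tends to infinity with $p$ (Theorem 4.3.1).

{\bf 4.} For abelian varieties of dimension 8, the minimal height in an isogeny class cannot be bounded in terms of $g$ and $n$ only (Theorem 5.2.1).

\subsection{Relations to earlier work}

Lam \cite{L1} considered local systems with infinite monodromy at all punctures. For fixed $p$ he proved finiteness of the set of trace fields of bounded degree which are {\it unramified} at $p$. For varying $p$ he proved it for fields which are {\it completely split} at $p$. He stated the expectation that both restrictions are unnecessary, and noted that his height bounds depend on $p$ outside the split case. Statement {\bf 2} confirms this expectation. The four point case was studied further in \cite{L2}, over $\C$ and in a fixed characteristic.

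The general strategy (Drinfeld's abelian scheme, a height bound, Zarhin's trick, a moduli space of finite type) goes back to Snowden and Tsimerman \cite{ST} and to Krishnamoorthy, Yang and Zuo \cite{KYZ}, and was applied to trace fields in \cite{L1}. The height bound in \cite{KYZ} is for split primes and uses the Frobenius untwisting of Xia \cite{Xia}.

Bakker, Shankar and Tsimerman \cite{BST} proved that abelian schemes of any given dimension over a given curve in characteristic $p$ form a bounded family up to $p$-power isogeny. For us the essential point is independence of $p$, and statement {\bf 4} shows that it fails in their generality. See also \cite{GLP} for the variation of the height in an isogeny class.

Our elementary modifications are those of Langton \cite{Lan}. Isogenies which change the signature, as ours may do, also appear in the description of Goren--Oort strata by Tian and Xiao \cite{TX}.

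\subsection{Other questions}

{\bf 1.} It is not known whether a rank two local system with finite monodromy at all punctures comes from an abelian scheme. When it comes from one of $GL_2$ type, Theorem 4.2.2 gives a finiteness statement for it.

{\bf 2.} Our finiteness theorems give no explicit bounds. Maeda's conjecture itself, that is the estimate $q/4$ in Example 1.1.1, remains open.

\subsection{Content of the paper}

In Section 2 we prove the Arakelov inequality. In Section 3 we put abelian schemes of bounded height into finitely many families over $\Z$ and study their endomorphisms. Section 4 contains the applications to local systems. In Section 5 we construct the example of dimension 8. Sections 3 and 4 use only the statement of Theorem 2.1.1 and the equality of the heights of dual abelian varieties.

\section{Arakelov inequality for abelian varieties of $GL_2$ type}

\subsection{Formulation of the theorem}

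Put $k=\Fp$. After an isogeny we can always assume that the ring of integers $\OO_F$ acts on $A$.

{\bf Theorem 2.1.1.} Let $K_0$ be a global field of characteristic $p$, and let $A$ be an abelian variety of $GL_2$ type over $K_0$ with an action of $\OO_F$. Let $K=k(X)$ be a Galois extension of $K_0$ which is finite over $kK_0$. Assume that $A_K$ is semistable and has good reduction on a curve $X\setminus S$ of type $(g,n)$. Then there is an $\OO_F$-linear isogeny $A\to B$ of $p$-power degree, defined over $K_0$, such that
$$h(B_K)\leq\frac{\dim A}{2}\,\max(0,\,2g-2+n).$$

{\bf Example 2.1.1.} For the universal elliptic curve over the modular curve of level $N\geq3$ prime to $p$, the height is equal to $\frac12(2g-2+n)$. It is minimal in the isogeny class, since the $j$-invariant is separable. So the constant cannot be improved.

The proof occupies the rest of this section. Among all $B$ admitting an isogeny $A\to B$ as in the theorem, we fix one for which $h=h(B_K)$ is minimal.

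\subsection{The Dieudonn\'e crystal and its components}

Let $W=W(k)$ and choose a lifting $(\mathcal X,\mathcal S)$ of $(X,S)$ to $W$. Denote by $\Fr$ the absolute Frobenius of $X$, and by $\sigma^*$ the Frobenius pullback of crystals. Let $\Lambda$ be the completed local ring of $\mathcal X$ at the generic point of $X$. It is a Cohen ring of $K$. We use two known facts.

{\bf D1)} (Kato and Trihan \cite[Sections 4, 5]{KT}, in contravariant form.) To a semistable abelian variety $B_K$ one associates functorially a logarithmic crystal. It is a vector bundle $M$ of rank $2\dim B$ on $\mathcal X$, with a connection $\nabla$ having logarithmic poles along $\mathcal S$, and with an injective horizontal map $\Phi:\sigma^*M\to M$ whose cokernel is killed by $p$. Outside $S$ it is the usual Dieudonn\'e crystal \cite{BBM}. The bundle $H=M/pM$ on $X$ fits into an exact sequence of vector bundles
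\begin{equation}\label{hodge}
0\to\omega_B\to H\to\omega_{B^t}^\vee\to0,
\end{equation}
where $B^t$ is the dual abelian variety. At the generic point the kernel of $\Phi:\Fr^*H\to H$ is $\Fr^*\omega_B$.

{\bf D2)} (de Jong \cite{dJ}.) The Dieudonn\'e functor is an anti-equivalence between $p$-divisible groups and Dieudonn\'e crystals over $K$. In particular, every $\nabla$-stable lattice $M''\subset M\otimes\Lambda$ with $pM''\subset\Phi\sigma^*M''\subset M''$ comes from an isogeny $B_K\to B''$ of $p$-power degree.

Let $\tau$ run over the ring homomorphisms $\OO_F\to k$, and put $\sigma\tau=\tau^p$. Each $\tau$ lies over a prime $v|p$, and the $\tau$ lying over $v$ form one cycle under $\sigma$. We write $e$ for the ramification index of $v$ and $\varpi$ for a fixed uniformizer of $F_v$. Then $\OO_F\otimes W=\prod_\tau R_\tau$, where $R_\tau=W[\varpi]$ is totally ramified of degree $e$ over $W$. Accordingly
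$$M=\bigoplus_\tau N_\tau,\qquad \Phi:\sigma^*N_\tau\to N_{\sigma\tau}.$$
The sheaf $N_\tau$ is locally free over $\mathcal X$, hence over the regular scheme $\mathcal X\otimes R_\tau$, and its rank there is two. Put $\overline N_\tau=N_\tau/\varpi N_\tau$. This is a rank two bundle on $X$ with a logarithmic connection. The reduction of $\sigma^*N_\tau$ modulo $\varpi$ is $\Fr^*\overline N_\tau$ with its canonical connection.

The ring $\Lambda_\tau=\Lambda\otimes_WR_\tau$ is a discrete valuation ring with residue field $K$. Let $\varpi^{a_\tau},\varpi^{b_\tau}$ be the elementary divisors of $\Phi:\sigma^*N_\tau\to N_{\sigma\tau}$ over $\Lambda_{\sigma\tau}$. We have
\begin{equation}\label{ab}
0\leq a_\tau\leq b_\tau\leq e,\qquad \sum_{\tau|v}(a_\tau+b_\tau-e)=0.
\end{equation}
The second relation is the condition on $\dim A[v^\infty]$ from Definition 1.2.1.

For a coherent sheaf on $\mathcal X$ killed by a power of $p$, we define the degree as the sum of the degrees of the graded pieces of any filtration whose graded pieces are sheaves on $X$. It is additive in exact sequences.

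{\bf Lemma 2.2.1.} We have $\deg\overline N_\tau=0$ for all $\tau$, and $\deg(M/\Phi\sigma^*M)=ph$. Also $h(B^t_K)=h$.

{\bf Proof.} The map $\det\Phi$ is invertible outside the special fiber, which is irreducible. So it is a power of $\varpi$ times an isomorphism $\sigma^*\det N_\tau\to\det N_{\sigma\tau}$. Therefore $\deg\overline N_{\sigma\tau}=p\deg\overline N_\tau$, and going around the cycle we get zero. It follows that $\deg H=0$, and (\ref{hodge}) gives the last statement.

The kernel of $\Fr^*H\to H$ and the sheaf $\Fr^*\omega_B$ are saturated and agree generically, so they are equal. Thus the image of this map has degree $-ph$, and its cokernel $M/\Phi\sigma^*M$ has degree $ph$. $\square$

\subsection{Two lines associated with Frobenius}

By a {\it line} we mean a subbundle of rank one. It is {\it horizontal} if it is stable under the connection, which can be checked at the generic point. Notice that two different lines in a rank two bundle of degree zero have degrees with non-positive sum. In particular, such a bundle has at most one line of positive degree.

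Fix $\tau$ and put $P=\sigma^*N_\tau$, $Q=N_{\sigma\tau}$, $\delta=b_\tau-a_\tau$. The map $\varphi=\varpi^{-a_\tau}\Phi:P\to Q$ is horizontal, and its reduction
$$\overline\varphi:\Fr^*\overline N_\tau\to\overline N_{\sigma\tau}$$
is non-zero. If $\delta=0$, then $\overline\varphi$ is generically an isomorphism.

If $\delta>0$, then $\overline\varphi$ has rank one. Its kernel is horizontal for the canonical connection, so it is equal to $\Fr^*\lambda$ for a line $\lambda\subset\overline N_\tau$. The saturation of its image is a horizontal line $\mu\subset\overline N_{\sigma\tau}$. The non-zero map $\Fr^*(\overline N_\tau/\lambda)\to\mu$ gives
\begin{equation}\label{lm}
\deg\mu\geq-p\deg\lambda.
\end{equation}

{\bf Lemma 2.3.1.} Let $\delta=e$. If $\overline N_{\sigma\tau}$ contains a horizontal line different from $\mu$, then $\lambda$ is horizontal.

{\bf Proof.} We work over $\Lambda$ and identify $P$ with a sublattice of $Q$ by $\varphi$. Choose $t\in\Lambda$ lifting a separating element of $K$, and use the Frobenius lifting with $t\mapsto t^p$. Put $\partial=d/dt$ and write $\nabla$ for $\nabla_\partial$.

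Let $x_1,x_2$ be a basis of $N_\tau$ such that $x_1$ lifts a generator of $\lambda$, and write $\nabla x_1=\alpha x_1+\theta x_2$. We have to show that the residue class $\overline\theta\in K$ is zero. The elements $x_1^\sigma,x_2^\sigma$ form a basis of $P$, and
$$\nabla x_i^\sigma=p\,t^{p-1}(\nabla x_i)^\sigma .$$
Since $\delta=e$, the lattice $Q$ has a basis $y,x_2^\sigma$ with
$$y=p^{-1}(x_1^\sigma+ux_2^\sigma),\qquad u\in\varpi\Lambda_{\sigma\tau}.$$
The line $\mu$ is generated by $x_2^\sigma$. Both $x_1^\sigma$ and $\nabla x_2^\sigma$ lie in $\varpi Q$, and therefore
$$\nabla y\equiv\big(t^{p-1}\theta^\sigma+p^{-1}\partial u\big)\,x_2^\sigma \pmod{\varpi Q}.$$

Write $u=pu_0+u_1\varpi+\dots+u_{e-1}\varpi^{e-1}$ with $u_i\in\Lambda$. Since $Q$ is stable under $\nabla$, the element $p^{-1}\partial u$ is integral. So all $p^{-1}\partial u_i$ with $i\geq1$ lie in $\Lambda$, and $p^{-1}\partial u\equiv\partial u_0$ modulo $\varpi$.

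A line different from $\mu$ is generated by $y+wx_2^\sigma$ with $w\in K$. It is horizontal only if
$$t^{p-1}\overline\theta^{\,p}+\partial(\overline u_0+w)=0.$$
The elements $1,t,\dots,t^{p-1}$ form a basis of $K$ over $K^p$, and a derivative has zero coefficient at $t^{p-1}$. Hence $\overline\theta=0$. $\square$

\subsection{Simultaneous modification}

Let $I$ be the set of those $\tau$ for which $\overline N_\tau$ contains a horizontal line of positive degree. This line is unique, and we denote it by $D_\tau$. Define $N'_\tau\subset N_\tau$ as the preimage of $D_\tau$ if $\tau\in I$, and put $N'_\tau=N_\tau$ otherwise. These are $\nabla$-stable vector bundles. Let $\varpi^{a'_\tau},\varpi^{b'_\tau}$, where $a'_\tau\leq b'_\tau$, be the elementary divisors of $\Phi$ with respect to the lattices $\sigma^*N'_\tau$ and $N'_{\sigma\tau}$. The exponents may be negative.

{\bf Proposition 2.4.1.} We have $b'_\tau-a'_\tau\leq e$ for all $\tau$.

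{\bf Proof.} We keep the notation of Section 2.3 and use the tree of homothety classes of lattices in $Q\otimes_{\Lambda_{\sigma\tau}}\mathrm{Frac}\,\Lambda_{\sigma\tau}$. The distance between $P$ and $Q$ in this tree is $\delta\leq e$, and $b'_\tau-a'_\tau$ is the distance between $P'=\sigma^*N'_\tau$ and $Q'=N'_{\sigma\tau}$.

The neighbours of a vertex correspond to lines in its reduction. If $\tau\in I$, then $P$ moves one step in the direction $\Fr^*D_\tau$, and otherwise it stays. If $\sigma\tau\in I$, then $Q$ moves one step in the direction $D_{\sigma\tau}$, and otherwise it stays.

Let $\delta=0$. If $\tau\in I$, then $\overline\varphi(\Fr^*D_\tau)$ generates a horizontal line of positive degree, which must be $D_{\sigma\tau}$. So $P'=Q'$ in the tree. If $\tau\notin I$, then the new distance is at most $1\leq e$.

Let $\delta>0$. The direction from $P$ to $Q$ is $\Fr^*\lambda$, and the direction from $Q$ to $P$ is $\mu$. There are three possibilities.

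{\bf 1.} $P$ moves away from $Q$, that is $\tau\in I$ and $D_\tau\neq\lambda$. Then $\deg\lambda<0$, and $\deg\mu>0$ by (\ref{lm}). Since $\mu$ is horizontal, we get $\sigma\tau\in I$ and $D_{\sigma\tau}=\mu$. So $Q$ moves towards $P$, and the distance remains $\delta$.

{\bf 2.} $Q$ moves away from $P$, that is $\sigma\tau\in I$ and $D_{\sigma\tau}\neq\mu$. Then $\deg\mu<0$, and $\deg\lambda>0$ by (\ref{lm}). If $\lambda$ is horizontal, then $\tau\in I$ and $D_\tau=\lambda$, so $P$ moves towards $Q$ and the distance remains $\delta$. If $\lambda$ is not horizontal, then $\tau\notin I$ and the new distance is $\delta+1$. In this case $\delta<e$ by Lemma 2.3.1.

{\bf 3.} Neither vertex moves away from the other. Then the distance does not increase. $\square$

{\bf Lemma 2.4.1.} There are integers $n_\tau\geq0$ such that $M''=\bigoplus_\tau\varpi^{n_\tau}N'_\tau$ satisfies $pM''\subset\Phi\sigma^*M''\subset M''$. They can be chosen invariant under the action of $\Gal(K/K_0)$ on the set of all $\tau$.

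{\bf Proof.} Rescaling replaces $a'_\tau$ and $b'_\tau$ by $a'_\tau+n_\tau-n_{\sigma\tau}$ and $b'_\tau+n_\tau-n_{\sigma\tau}$. So we need
\begin{equation}\label{diff}
b'_\tau-e\leq n_{\sigma\tau}-n_\tau\leq a'_\tau .
\end{equation}
The sum $\sum_{\tau|v}(a'_\tau+b'_\tau-e)$ does not depend on the choice of lattices, so it is zero by (\ref{ab}). Hence there are unique rational numbers $r_\tau$ with
$$r_{\sigma\tau}-r_\tau=\frac{a'_\tau+b'_\tau-e}{2},\qquad\sum_{\tau|v}r_\tau=0.$$
They satisfy (\ref{diff}) by Proposition 2.4.1. The bounds in (\ref{diff}) are integers, so the integer parts $\lfloor r_\tau\rfloor$ satisfy it too. It remains to add a large common constant. The numbers $r_\tau$ are Galois invariant because they are unique and the lines $D_\tau$ are canonical. $\square$

\subsection{End of the proof}

{\bf Proposition 2.5.1.} The set $I$ is empty.

{\bf Proof.} By {\bf D2)} the lattice $M''$ defines an isogeny $B_K\to B''$. Its kernel is stable under $\OO_F$. It is also stable under $\Gal(K/K_0)$, which permutes the lines $D_\tau$ and preserves the numbers $n_\tau$. So the isogeny descends to $K_0$, and $B''$ is one of the varieties among which $B$ was chosen.

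The crystal of $B''$ and the bundle $M''$ agree outside the special fiber of $\mathcal X$ and at the generic point of this fiber. Since $\mathcal X$ is regular of dimension two, they coincide.

Put $m=\sum_{\tau\in I}\deg D_\tau$. For $\tau\in I$ the quotient $N_\tau/N'_\tau=\overline N_\tau/D_\tau$ has degree $-\deg D_\tau$. The quotient $N'_\tau/\varpi^{n_\tau}N'_\tau$ is an iterated extension of copies of $N'_\tau/\varpi N'_\tau$, which has degree zero. Applying $\sigma^*$ replaces each of these pieces by its Frobenius pullback. Therefore
$$\deg(M/M'')=-m,\qquad\deg(\sigma^*M/\sigma^*M'')=-pm.$$
Computing $\deg(M/\Phi\sigma^*M'')$ in two ways and using Lemma 2.2.1, we obtain $ph-pm=-m+p\,h(B'')$, that is
$$h(B'')=h-\frac{p-1}{p}\,m.$$
If $I$ is not empty, then $m>0$, which contradicts the minimality of $h$. $\square$

{\bf Proof of Theorem 2.1.1.} Put $\chi=\max(0,2g-2+n)$. A line $L\subset\overline N_\tau$ of positive degree is not horizontal, by Proposition 2.5.1. So the connection gives a non-zero map
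$$L\to(\overline N_\tau/L)\otimes\Omega^1_X(S),$$
and $2\deg L\leq\chi$. A subsheaf of rank two has degree at most zero. Thus every subsheaf of $\overline N_\tau$ has degree at most $\chi/2$.

The powers of $\varpi$ give a filtration of $H$ in which each $\overline N_\tau$ occurs $e$ times as a graded piece. The total number of pieces is $[F:\Q]=\dim A$. Intersecting this filtration with $\omega_B$, we get $\deg\omega_B\leq\frac{\chi}{2}\dim A$. $\square$

{\bf Remark 2.5.1.} The Lie algebra of $B$ need not be free over $\OO_F\otimes K$, and we have no control over the degree of a polarization of $B$. This causes no difficulty below, because of Zarhin's trick.

\section{Families over $\Z$}

\subsection{Abelian schemes of bounded complexity}

Put $N=3$ if $p\neq3$, and $N=4$ if $p=3$. Let $C$ be an abelian scheme over a curve $U$ over $\Fp$. The {\it level cover} $U'=X'\setminus S'$ of $U$ is the minimal Galois cover over which $C[N]$ becomes constant. We denote its group by $G$. By Raynaud's criterion $C$ is semistable over $X'$.

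{\bf Definition 3.1.1.} If $C$ is principally polarized, then the {\it complexity} of $(U,C)$ is the maximum of four numbers: $\dim C$, the genus of $X'$, the degree of $S'$, and the height of $C$ over $X'$.

{\bf Proposition 3.1.1.} For each $c$ there are finitely many integral schemes $T$ of finite type, each of them smooth over $\Z$ or over some $\F_p$, and over each $T$ the following data:

{\bf 1.} smooth proper curves $\mathcal X,\mathcal X'$ with unions of disjoint sections $\mathcal S,\mathcal S'$, and a Galois cover $\mathcal U'\to\mathcal U$ of the complements,

{\bf 2.} a principally polarized abelian scheme $\mathcal C$ over $\mathcal U$, whose pullback to $\mathcal U'$ extends to a semiabelian scheme over $\mathcal X'$ with split toric part of constant rank along each section of $\mathcal S'$,

\noindent such that every $(U,C)$ of complexity at most $c$, in any characteristic $p$, occurs together with its level cover as a geometric fiber of one of these families.

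{\bf Proof.} The minimal compactification $\mathcal A^*$ of the moduli space of principally polarized abelian varieties with level $N$ structure is projective over $\Z[1/N,\zeta_N]$, and the Hodge line bundle is ample on it \cite[Chapter V]{FC}. The scheme $C$ gives a $G$-equivariant morphism $X'\to\mathcal A^*$ whose degree is the height of $C$ over $X'$. There are finitely many possibilities for the subgroup $G$ of the symplectic group modulo $N$.

By the theory of Hilbert schemes, the pointed curves $X$ and $X'$, the action of $G$ on $X'$, and the morphisms $X'\to X$ and $X'\to\mathcal A^*$ are parameterized by a scheme of finite type over $\Z$. We impose the conditions that $U'\to U$ is a $G$-torsor and that $U'$ maps equivariantly to the open moduli space. These conditions are constructible. Over the reduced strata where they hold, the universal polarized abelian scheme descends from $\mathcal U'$ to $\mathcal U$.

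The remaining properties are obtained by noetherian induction. They hold over a finite extension of the function field of an integral stratum, hence over a scheme $T$ dominating this stratum. After shrinking, $T$ is smooth over $\Z$ or over $\F_p$. Its image contains a dense open subset of the stratum, and we continue with the complement. $\square$

{\bf Remark 3.1.1.} Let $s,s'$ be two geometric points of the same $T$, and let $\ell$ be invertible at both. The inertia groups along $\mathcal S'$ act unipotently on the $\ell$-adic Tate module, so this local system is tame. By the specialization theorem for tame covers \cite[Expos\'e XIII]{SGA1}, there is an isomorphism $V_\ell(\mathcal C_s)\cong V_\ell(\mathcal C_{s'})$ which identifies the images of $\pi_1(\mathcal U'_s)$ and $\pi_1(\mathcal U'_{s'})$. If $|G|$ is invertible at $s$ and $s'$, then the same holds for $\mathcal U$, compatibly with the inertia groups.

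\subsection{Endomorphisms in the presence of a degenerate fiber}

{\bf Lemma 3.2.1.} Take one of the families from Proposition 3.1.1, and assume that $\mathcal C$ is totally degenerate along a section $z$ of $\mathcal S'$. Then for every geometric point $s$ of $T$ the restriction map
$$\End_{\mathcal U'}(\mathcal C)\to\End_{\mathcal U'_s}(\mathcal C_s)$$
is injective with finite cokernel. Only finitely many rings with Rosati involution occur on the right hand side.

{\bf Proof.} Choose $\ell$ invertible at $s$. Let $\kappa$ and $L$ be the function fields of $T$ and of $\mathcal X'$, and put $V=V_\ell(\mathcal C_L)$. The field $L$ is finitely generated. By the theorems of Faltings, Zarhin and Mori \cite{FW,Za}, the representation of $\Gal_L$ on $V$ is semisimple and its commutant is $\End(\mathcal C_L)\otimes\Q_\ell$.

The geometric monodromy group $\Gamma$ is normal in the image of $\Gal_L$. Hence it also acts semisimply, and the algebra $\mathcal R=\End_\Gamma(V)$ is semisimple.

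Let $V_0\subset V$ be the Tate module of the torus at $z$. It is the space of invariants of the inertia group, and the logarithm of monodromy gives an isomorphism $V/V_0\to V_0$ commuting with $\mathcal R$. So an element of $\mathcal R$ which vanishes on $V_0$ also vanishes on $V/V_0$. The kernel of $\mathcal R\to\End(V_0)$ is therefore an ideal with zero square, and it must be zero.

The torus is split, so the decomposition group at $z$ acts on $V_0$ by scalars. It follows that it commutes with $\mathcal R$. This group maps onto $\Gal_\kappa$, so together with $\Gamma$ it generates the image of $\Gal_L$. We conclude that $\mathcal R=\End(\mathcal C_L)\otimes\Q_\ell$.

Endomorphisms of $\mathcal C_L$ extend over the normal scheme $\mathcal U'$ \cite[I.2.7]{FC}, and the restriction to $s$ is injective. By Remark 3.1.1 the rank of $\End_{\mathcal U'_s}(\mathcal C_s)$ is at most $\dim\mathcal R$. This proves the first statement. The second follows because an order in a semisimple $\Q$-algebra is contained in only finitely many orders: all of them lie in its dual lattice for the trace form. $\square$

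\subsection{Application of the Arakelov inequality}

{\bf Lemma 3.3.1.} Let $A$ be an abelian scheme over a curve $U$ of type $(g,n)$ over a finite field, with $\dim A\leq d$ and $\Sw(A)\leq c$.

{\bf 1.} The genus of the level cover of $U_{\Fp}$ and its number of punctures are bounded in terms of $g,n,d,c$.

{\bf 2.} If $A$ is of $GL_2$ type, then $A^8$ is isogenous over $U$ to a principally polarized abelian scheme $C$ whose complexity over $\Fp$ is bounded in terms of $g,n,d,c$.

{\bf Proof.} The order of $G$ is at most $|GL_{2d}(\Z/N)|$. The wild inertia group at a puncture acts on $A[N]$ and on the corresponding Tate module through the same finite group. So the upper ramification breaks of the level cover are bounded by the local Swan conductor of $A$. By the conductor--discriminant formula the different has degree at most $|G|(n+c)$. This gives the first statement.

For the second, we may assume that $\OO_F$ acts on $A$. Apply Theorem 2.1.1 with $K_0$ the function field of $U$ and $K$ the function field of the level cover. We obtain an abelian scheme $B$ over $U$ of bounded height, with $B[N]\cong A[N]$. By Zarhin's trick \cite[IX.1]{MB}, the scheme $C=(B\times B^t)^4$ has a principal polarization defined over $K_0$. It has the same level cover, and its height is $8h(B_K)$ by Lemma 2.2.1. $\square$

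\section{Trace fields}

\subsection{Local systems with infinite monodromy at a puncture}

We use the following theorem of Drinfeld \cite{Dr}, in the form recorded in \cite[Section 2]{KYZ} and \cite[Section 2]{L1}. Let $\LL$ be an irreducible rank two local system on a curve $U$ over $\F_q$, with $\det\LL=\Ql(-1)$ and with infinite monodromy at a puncture $z$. Put $E=E(\LL)$. Then there is an abelian scheme $A$ over $U$ of dimension $[E:\Q]$ with $\End_U(A)\otimes\Q=E$ and
\begin{equation}\label{dr}
H^1(A,\Ql)=\bigoplus_{\iota:E\to\Ql}\LL_\iota ,
\end{equation}
where the Frobenius traces of $\LL_\iota$ are the images under $\iota$ of those of $\LL$.

The toric part of the potential reduction of $A$ at $z$ is non-zero, and its rational character group is a vector space over $E$. So this reduction is totally degenerate, and $A$ is of $GL_2$ type. The $L$-functions of all $\LL_\iota$ have the same degree, so the Grothendieck--Ogg--Shafarevich formula gives $\Sw(A)=[E:\Q]\,\Sw(\LL)$.

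{\bf Theorem 4.1.1.} Fix $g,n,d,c$. There is a finite set of number fields with the following property. Let $U$ be a curve of type $(g,n)$ over any finite field. Let $\LL$ be an irreducible rank two local system on $U$ with $\det\LL=\Ql(-1)$, with $\Sw(\LL)\leq c$, and with infinite monodromy at some puncture. If $[E(\LL):\Q]\leq d$, then $E(\LL)$ is isomorphic to a field from this set.

{\bf Proof.} Let $A$ be as above and let $C$ be given by Lemma 3.3.1. Denote by $K_0$ the function field of $U$ and by $K$ that of the level cover. By Proposition 3.1.1 and Lemma 3.2.1, the ring $\End(C_K)$ with its Rosati involution $\dagger$ belongs to a finite list which depends only on $g,n,d,c$.

The polarization is defined over $K_0$, so $\Gal(K/K_0)$ acts on this ring by automorphisms commuting with $\dagger$. The group of all such automorphisms is finite, because it preserves the positive definite form $\mathrm{Tr}(xx^\dagger)$. Hence there are finitely many possibilities for the algebra of invariants
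$$\End(C_{K_0})\otimes\Q\cong M_8(E(\LL)),$$
and for its center. $\square$

{\bf Corollary 4.1.1.} Fix $g,d$ and $n\geq1$. Consider all irreducible rank two local systems with determinant $\Ql(-1)$ and with infinite monodromy at every puncture, on all curves of type $(g,n)$ over all finite fields. Only finitely many of their trace fields have degree at most $d$.

{\bf Proof.} At each puncture $z$ the inertia group acts unipotently after a twist by a local character of order at most two. For $p\neq2$ this means that $\Sw(\LL)=0$.

For $p=2$ these characters are Artin--Schreier characters of local functions $f_z$. Choose one puncture $z_0$. Since $H^1(X,\OO(2g\,z_0))=0$, there is a regular function $f$ on $U$ such that $f-f_z$ is regular at each $z\neq z_0$ and $f-f_{z_0}$ has a pole of order at most $2g$ at $z_0$. The twist of $\LL$ by the Artin--Schreier character of $f$ has the same determinant and the same trace field, and its Swan conductor is at most $4gn$. In both cases Theorem 4.1.1 applies. $\square$

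This is the statement expected in \cite{L1}.

\subsection{Lifting to characteristic zero, and adjoint trace fields}

In this section no degenerate fiber is required, and the curve may be projective.

{\bf Theorem 4.2.1.} Fix $g,n,d,c$. There is $p_0$ with the following property. Let $A$ be an abelian scheme of $GL_2$ type over a curve $U$ of type $(g,n)$ over a finite field of characteristic $p>p_0$, with $\dim A\leq d$ and $\Sw(A)\leq c$. Then $U_{\Fp}$ has a lifting to $W(\Fp)$, as a curve of type $(g,n)$, which carries an abelian scheme with special fiber isogenous to $A^8$. If $A$ has potentially totally degenerate reduction at a puncture, then every endomorphism of the special fiber has a non-zero multiple which lifts.

{\bf Proof.} Apply Lemma 3.3.1 and Proposition 3.1.1. Take $p_0$ larger than the orders of the groups $G$ and larger than the characteristics of those $T$ which lie over a finite field. For $p>p_0$ the scheme $C$ is the fiber at a point of some $T$ smooth over $\Z$, and this point lifts to $W(\Fp)$. The last statement follows from Lemma 3.2.1 by taking invariants under $G$. $\square$

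For any $A$ of $GL_2$ type we have a decomposition as in (\ref{dr}), indexed by the embeddings $\iota:F\to\Ql$. The characteristic polynomial of Frobenius at a closed point $x$ on $\LL_\iota$ is the image of a polynomial $Y^2-\alpha_xY+\beta_x\in F[Y]$ independent of $\ell$. The {\it adjoint trace field} $E^{\ad}\subset F$ is generated by the numbers $\alpha_x^2/\beta_x$. We say that $A$ has {\it large monodromy} if the Zariski closure of the geometric monodromy group of $\LL_\iota$ contains $SL_2$. This condition does not depend on $\ell$ and $\iota$ \cite{Ch}.

{\bf Theorem 4.2.2.} Fix $g,n,d,c$. Only finitely many fields are adjoint trace fields of abelian schemes $A$ of $GL_2$ type with large monodromy, with $\dim A\leq d$ and $\Sw(A)\leq c$, over curves of type $(g,n)$ over finite fields.

{\bf Proof.} Let $\mathfrak g_\ell$ be the Lie algebra of the Zariski closure of the geometric monodromy group of $V_\ell(A)$. The determinants of the $\LL_\iota$ have finite geometric monodromy by class field theory. So $\mathfrak g_\ell\otimes\Ql$ embeds into $\prod_\iota\mathfrak{sl}(\LL_\iota)$, and it maps onto each factor. Hence it is a product of copies of $\mathfrak{sl}_2$, indexed by the different kernels of these projections.

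The projections are equivariant for the arithmetic fundamental group. Therefore two of them have the same kernel exactly when $\mathfrak{sl}(\LL_\iota)$ and $\mathfrak{sl}(\LL_{\iota'})$ are isomorphic local systems on $U$. By the Chebotarev theorem this means that $\iota$ and $\iota'$ agree on $E^{\ad}$. Thus the set of simple factors is $\mathrm{Hom}(E^{\ad},\Ql)$, together with its action of $\Gal(\Ql/\Q_\ell)$. In other words, $\mathfrak g_\ell$ determines $E^{\ad}\otimes\Q_\ell$.

Suppose that two schemes $A$ lead to points of the same $T$ in Proposition 3.1.1. By Remark 3.1.1 their Lie algebras $\mathfrak g_\ell$ are isomorphic for almost all $\ell$. So their adjoint trace fields have the same completely split primes, up to finitely many, and hence the same Galois closure. There are finitely many $T$, and the theorem follows. $\square$

\subsection{The case of the projective line with 4 singular points}

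Recall that Beauville \cite{Be} found all non-isotrivial semistable elliptic surfaces over $\P^1_\C$ with four singular fibers. There are six of them.

{\bf Theorem 4.3.1.} For every $d$ there is $p_0$ with the following property. Let $q$ be a power of a prime $p>p_0$, and let $t\in\F_q\setminus\{0,1\}$. Let $\LL$ be an irreducible rank two local system on $\P^1\setminus\{0,1,t,\infty\}$ with determinant $\Ql(-1)$ and with non-trivial unipotent monodromy at all four points. Then either $[E(\LL):\Q]>d$, or $E(\LL)=\Q$ and $t$ is the reduction of a cross-ratio of the four singular points of one of Beauville's families.

{\bf Proof.} Let $E=E(\LL)$ have degree at most $d$. Apply Theorem 4.2.1 to Drinfeld's abelian scheme and choose an embedding $W(\Fp)\subset\C$. We get a lifting $\tilde t$ of $t$ and an abelian scheme over $\P^1_\C\setminus\{0,1,\tilde t,\infty\}$ with an action of $M_8(E)$ up to isogeny. Its first cohomology with complex coefficients is $\bigoplus_\iota V_\iota^{\oplus 8}$, where each $V_\iota$ is a polarized complex variation of Hodge structure of rank two. By Remark 3.1.1 the four local monodromies of $V_\iota$ are non-trivial and unipotent.

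We now use the degree computation from \cite[Section 2]{L2}. The local system $V_\iota$ is not unitary, so its Hodge filtration is given by a line $L$ in the canonical extension. This extension has degree zero, the Higgs field is non-zero, and $\deg L>0$ \cite{Si}. Since $2g-2+n=2$, we get $\deg L=1$, and the Higgs field is an isomorphism $\OO(1)\to\OO(-1)\otimes\Omega^1(S)$. This Higgs bundle does not depend on $\iota$. By Simpson's correspondence \cite{Si}, all $V_\iota$ are irreducible and isomorphic.

By Remark 3.1.1 again, all $\LL_\iota$ are geometrically irreducible and geometrically isomorphic. They have the same determinant, so each $\LL_\iota$ is the twist of $\LL$ by a character of $\Gal(\overline\F_q/\F_q)$ sending Frobenius to a sign $\varepsilon_\iota$.

At the rational point $0$, Frobenius acts on the rational character group of the torus by an element $u\in E$. Its eigenvalues on $\LL_\iota$ are $\iota(u)^{\pm1}$ and $q\,\iota(u)^{\pm1}$, with the same exponent in both. The determinant condition gives $u^2=1$. So these eigenvalues do not depend on $\iota$, and $\varepsilon_\iota=1$. Hence all $\LL_\iota$ are isomorphic to $\LL$, and $E=\Q$.

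The complex abelian scheme is now isogenous to a power of an elliptic scheme with four semistable singular fibers. This is one of Beauville's families. $\square$

\section{An example of dimension 8}

B\"ultel \cite{Bu} discovered that abelian schemes in characteristic $p$ can have monodromy representations which are impossible over $\C$. We need examples of this kind over curves whose genus stays bounded when $p$ varies.

\subsection{A family over a surface}

Let $U=\P^1\setminus\{0,1,\infty\}$. For $t\in U$ consider the curve $Y_t$ of genus four given by
$$y^5=x(x-1)(x-t).$$
Its first cohomology is the sum of rank two eigenspaces $V_j$, $j\in(\Z/5)^*$, where $V_j$ contains the class of $dx/y^j$ for $j=1,\dots,4$. The holomorphic forms are
$$\frac{dx}{y^2},\qquad\frac{dx}{y^3},\qquad\frac{dx}{y^4},\qquad\frac{x\,dx}{y^4}.$$
So $V_1$ has type $(0,1)$, the space $V_4$ has type $(1,0)$, and $V_2,V_3$ contain both types.

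The local system $V_2$ is hypergeometric with all exponent differences equal to $1/5$, so its projective monodromy group is the triangle group $(5,5,5)$. The other $V_j$ are its Galois conjugates. Hence the Zariski closure of the monodromy group of each $V_j$ has identity component $SL_2$.

The tensor product over $\Q(\zeta_5)$ of $H^1(Y_t,\Q)$ and $H^1(Y_{t'},\Q)$, with a twisted action of $\zeta_5$ on the second factor, is a variation of weight two on $U\times U$. Its complexification is
\begin{equation}\label{box}
\bigoplus_jV_j\boxtimes V_{2j}.
\end{equation}
The summands with $j=2,4$ have types $(2,0),(1,1)$, and those with $j=1,3$ have types $(1,1),(0,2)$. Take a constant Hodge structure of rank one over $\Q(\zeta_5)$ with type $(1,0)$ for $j=2,4$ and type $(0,1)$ for $j=1,3$, and tensor with its inverse. This is a half twist in the sense of van Geemen \cite{vG}.

We obtain a polarizable variation of types $(1,0),(0,1)$ with the same monodromy, and this monodromy preserves a lattice. By \cite[4.4.3]{De1} it comes from an abelian scheme $\mathcal B$ of dimension 8 over $U\times U$.

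\subsection{Restriction to the graph of Frobenius}

{\bf Theorem 5.2.1.} There is a constant $c$ and, for every sufficiently large prime $p\equiv\pm2\pmod5$, a semistable abelian scheme $A_p$ of dimension 8 over a curve over $\Fp$ of type $(g_p,n_p)$ with $g_p,n_p\leq c$, such that the minimal height in the isogeny class of $A_p$ tends to infinity with $p$.

{\bf Proof.} The scheme $\mathcal B$ is defined over a finitely generated subring of $\C$ containing $\zeta_5$ and $1/15$. So it has a reduction over $\Fp$ for all large $p$. By Abhyankar's lemma and tame specialization, the first $3$-adic cohomology of the reduction is still given by (\ref{box}). Pull this reduction back by the map $t\mapsto(t,t^p)$.

The relative Frobenius $Y_t\to Y_{t^p}$ induces an isomorphism on cohomology, and it intertwines the automorphisms $y\mapsto\zeta y$ and $y\mapsto\zeta^py$. Since $2p^{\pm1}\equiv\pm1\pmod5$, the pullback of $V_{2j}$ by $t\mapsto t^p$ is geometrically isomorphic to $V_j$ or to $V_{-j}=V_j^\vee$.

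The resulting abelian scheme over $U$ is therefore tame, and we define $A_p$ as its pullback to the level cover. It is semistable, and the type of this cover is bounded. On the identity component of the monodromy group, $H^1(A_p)$ is the sum of trivial representations and of the representations $Sym^2V_j$. The latter are irreducible, self-dual and of rank three.

Suppose that for infinitely many $p$ the scheme $A_p$ is isogenous to a scheme $B_p$ of bounded height. Then the schemes $(B_p\times B_p^t)^4$ have bounded complexity. So one of them occurs in a family from Proposition 3.1.1 whose base $T$ is smooth over $\Z$. Take a complex point of $T$ and use Remark 3.1.1. After passing to a finite cover, we get an abelian scheme over a complex curve with infinite monodromy, such that every irreducible constituent $\mathbb V$ of its first cohomology is self-dual of rank one or three.

By Deligne \cite[1.13]{De2}, each $\mathbb V$ carries a polarizable complex variation of Hodge structure, unique up to a shift, and a shift of it embeds into the first cohomology. So it has at most two non-zero Hodge numbers. By uniqueness and self-duality the sequence of Hodge numbers is symmetric. Since the rank is odd, there is only one non-zero Hodge number, and $\mathbb V$ is unitary. Thus the monodromy group lies in a compact group and preserves a lattice, so it is finite. This is a contradiction. $\square$

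{\bf Remark 5.2.1.} Lam \cite{L1} asked for a bound on the minimal height in an isogeny class in terms of $g$, $n$, the dimension and $p$. Theorem 5.2.1 shows that $p$ cannot be omitted from this list in general. By Theorem 2.1.1 it can be omitted for abelian varieties of $GL_2$ type.

\end{document}
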